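\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Br}{\operatorname{Br}}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Convex regions, injective metrics and\\ Deligne complexes of Euclidean type}
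\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{center}
\begin{minipage}{0.8\textwidth}
\textsc{Abstract.} We prove that the piecewise $\ell^\infty$ metric on the Deligne complex of an Artin group of type $\tilde{B_n}$ or $\tilde{D_n}$ is injective, for every $n$. These complexes have a Helly thickening and a unique convex bicombing. We then determine exactly which irreducible Euclidean types have a Deligne complex with an invariant injective metric.

More generally, the Deligne complex of a subarrangement of the arrangement of type $\tilde{C_n}$ is injective if and only if all its double intersections are orthogonal, and all such arrangements are $K(\pi,1)$. The main step is a proof of Haettel's conjecture on the Artin complex of type $D_n$, which we obtain from a Helly property for convex regions of the hyperbolic plane.
\end{minipage}
\end{center}

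\tableofcontents

\section*{Introduction}

A geodesic metric space is injective if its closed balls have the Helly property, and a connected graph is Helly if the same holds for its combinatorial balls. Injective spaces share many features of CAT(0) spaces. For simplicial complexes they have one great advantage: injectivity can be recognized from the combinatorics of the links.

\medskip

Haettel~\cite{Hae24} applied this idea to the Deligne complex $\Delta$ of an Artin group of Euclidean type. For the piecewise $\ell^\infty$ metric, he proved that $\Delta$ is injective in type $\tilde{C_n}$, and that $\Delta \times \R$ is injective in type $\tilde{A_n}$. He also conjectured that every Deligne complex has an invariant metric with a convex, consistent, reversible geodesic bicombing, and he proved it for these two families. This is a weak form of the conjecture of Charney and Davis~\cite{CD95} that the Moussong metric on $\Delta$ is CAT(0).

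Both conjectures imply that $\Delta$ is contractible, which is the $K(\pi,1)$ conjecture. Contractibility was proved in Euclidean type by Paolini and Salvetti~\cite{PS21}, and a recent preprint of OpenAI~\cite{Ope26} establishes it for all Artin groups. The metric statements are stronger, and they have remained open for the two other infinite families of Euclidean types. Our first result settles Haettel's conjecture for these families.

\begin{mthm}[Theorem~\ref{thm:artin}] \label{mthm:artin}
Let $\Delta$ be the Deligne complex of the Artin group of type $\tilde{B_n}$ or $\tilde{D_n}$, with $n \geq 3$. The piecewise $\ell^\infty$ metric on $\Delta$ is injective, and the thickening of $\Delta$ is a Helly graph. Moreover $\Delta$ has a unique convex geodesic bicombing, which is consistent, reversible and invariant under the Artin group.
\end{mthm}

Here $\tilde{D_3}=\tilde{A_3}$. So the factor $\R$ can be removed in type $\tilde{A_3}$, an exception to the expectation expressed in~\cite{Hae24}. Using a theorem of Hoda~\cite{Hod23}, we show that the list of types is now complete, even if arbitrary metrics are allowed.

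\begin{mthm}[Theorem~\ref{thm:classification}] \label{mthm:classification}
Let $A$ be an irreducible Artin group of Euclidean type, with Deligne complex $\Delta$. Consider metrics inducing the usual topology.
\begin{itemize}
\item There is an $A$-invariant injective metric on $\Delta$ if and only if the type is $\tilde{A_1}$, $\tilde{A_3}$, $\tilde{B_n}$, $\tilde{C_n}$ or $\tilde{D_n}$.
\item There is an $(A \times \Z^k)$-invariant injective metric on $\Delta \times \R^k$, for some $k \geq 0$, if and only if the type is $\tilde{A_n}$, $\tilde{B_n}$, $\tilde{C_n}$ or $\tilde{D_n}$.
\end{itemize}
\end{mthm}

Theorem~\ref{mthm:artin} is a special case of a result which requires no symmetry. Any locally finite arrangement $\cA$ of affine hyperplanes of $\R^n$ has a Deligne complex $\Delta(\cA)$, also called its Falk complex (see~\cite{Fal95} and Section~\ref{sec:review}). Let
$$\cC_n=\{x_i=k \mid 1 \leq i \leq n,\ k \in \Z\} \cup \{x_i \pm x_j=2k \mid i<j,\ k \in \Z\}$$
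be the reflection arrangement of type $\tilde{C_n}$. We say that $\cA$ has \emph{orthogonal double intersections} if, whenever a subspace of codimension $2$ lies on exactly two hyperplanes of $\cA$, these hyperplanes are orthogonal for the standard scalar product.

\begin{mthm}[Theorem~\ref{thm:arrangements}] \label{mthm:arrangements}
Let $\cA$ be any subset of $\cC_n$. The piecewise $\ell^\infty$ metric on $\Delta(\cA)$ is injective if and only if $\cA$ has orthogonal double intersections. In that case the complement of the complexification of $\cA$ is aspherical.
\end{mthm}

The condition holds for the four infinite families of Euclidean reflection arrangements. It also holds for the uncountably many arrangements obtained from $\cC_n$ by deleting an arbitrary set of hyperplanes $x_i=k$.

The idea of putting an injective metric on a Falk complex is due to Goldman and Huang~\cite{GH25}. They consider arrangements which are locally products of arrangements of type $B$, of type $D$ and of ``skewed'' type $A$. Their result is unconditional in dimension at most $4$. In higher dimension it depends on a conjecture of Haettel about the spherical type $D_n$ (see~\cite[end of Section~6]{Hae24}, \cite[Conjecture~7.5]{Hua24b} and \cite[Conjecture~2.17]{GH25}). The same conjecture was the obstacle to Theorem~\ref{mthm:artin}, and we prove it.

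\begin{mthm}[Corollary~\ref{cor:Dn}] \label{mthm:Dn}
For every $n \geq 3$, the poset of vertices of the subdivided Artin complex of type $D_n$, with a minimum added, is a flag semilattice.
\end{mthm}

The semilattice property concerns $4$-cycles, and it follows from work of Huang~\cite{Hua24a}. The flag property concerns $6$-cycles, and Huang~\cite{Hua24b} proved it for $n=3$ and $n=4$. Conditions of this kind are also the hypotheses of the reduction theorems of~\cite{GH26}. That article announces a companion paper verifying them for many groups, which we have not seen.

\medskip

Our proof starts from the decomposition of the Artin groups of types $B_n$ and $D_n$ as semidirect products of a free group by a braid group (see Crisp and Paris~\cite{CP05}; it is closely related to Brieskorn's fibrations~\cite{Bri73}). We combine it with the lattice of cut-curves of Bessis~\cite{Bes06} and Crisp--McCammond. The vertices of the Artin complex then become convex regions in the universal cover of a hyperbolic disc with $n$ cone points of order $2$. If three regions contradicted the flag property, their sides would enclose a triangle whose boundary has rotation number zero, and the Poincar\'e--Hopf formula forbids this.

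\medskip

We do not prove the bicombing conjecture in general, and we prove nothing about the Moussong metric. Among irreducible Euclidean types, the bicombing conjecture is now open only for $\tilde{F_4}$, $\tilde{E_6}$, $\tilde{E_7}$ and $\tilde{E_8}$. By Theorem~\ref{mthm:classification}, these four cases need metrics which are not injective.

\subsection*{Structure of the article}

Section~\ref{sec:review} collects what we need about injective metrics and about the Deligne complex of an arrangement. In Section~\ref{sec:regions}, we define the poset of regions and prove that it is a flag semilattice. In Section~\ref{sec:central}, we describe the local models and deduce Theorem~\ref{mthm:Dn}. Theorem~\ref{mthm:arrangements} is proved in Section~\ref{sec:affine}, and Theorems~\ref{mthm:artin} and~\ref{mthm:classification} in Section~\ref{sec:artin}.

\section{Review of injective metrics and Deligne complexes} \label{sec:review}

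\subsection{Semilattices and injective metrics}

\begin{defi}[Flag semilattice]
A \emph{flag semilattice} is a graded poset of finite rank, with a minimum, such that:
\begin{itemize}
\item two elements with a common upper bound have a join;
\item three elements which pairwise have upper bounds have a common upper bound.
\end{itemize}
\end{defi}

Such a poset is a meet-semilattice: by the first condition, a maximal lower bound of two elements is their meet.

Let $X$ be a finite-dimensional simplicial complex with \emph{ordered simplices}, i.e.\ with compatible total orders on the vertex sets of its simplices. Identify each $k$-simplex with $\{1 \geq x_1 \geq \dots \geq x_k \geq 0\}$, with the $\ell^\infty$ metric. The resulting length metric is the \emph{orthoscheme metric}. This applies to the geometric realization $|L|$ of a poset $L$ of finite rank.

An edge $a<b$ of $X$ is \emph{maximal} if every common neighbour $c$ of $a$ and $b$ gives an ordered triangle $a<c<b$. The \emph{thickening} of $X$ is the graph on $X^{(0)}$ in which $x$ and $y$ are adjacent if there are simplices $a \leq x \leq b$ and $a \leq y \leq b$.

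\begin{thm}[{Haettel \cite[Theorems~6.3, 1.11, 1.14 and 1.15]{Hae24}}] \label{thm:haettel}
Let $X$ be a finite-dimensional simplicial complex with ordered simplices, with its orthoscheme metric.
\begin{enumerate}
\item If $X=|L|$ for a flag semilattice $L$, then $X$ is injective.
\item If $X$ is simply connected, and if for some $\varepsilon>0$ all closed balls of radius $\varepsilon$ are injective, then $X$ is injective.
\item If $X$ is injective and every maximal simplex contains a maximal edge, then the thickening of $X$ is a Helly graph.
\end{enumerate}
\end{thm}

Closed balls, $\ell^\infty$ products and $1$-Lipschitz retracts of injective spaces are injective (see~\cite{Lan13}).

A \emph{geodesic bicombing} chooses a constant speed geodesic $\sigma_{xy}:[0,1] \to X$ from $x$ to $y$, for all $x,y \in X$. It is \emph{convex} if all the functions $t \mapsto d(\sigma_{xy}(t),\sigma_{x'y'}(t))$ are convex, and \emph{conical} if they are bounded by $(1-t)d(x,x')+td(y,y')$. It is \emph{consistent} (resp.\ \emph{reversible}) if the family of chosen geodesics is closed under taking subsegments (resp.\ under reversal).

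The next lemma is a small variation on results of Descombes and Lang~\cite{DL15}, who prove existence for proper spaces. See also~\cite{Hae25}.

\begin{lem} \label{lem:bicombing}
Let $X$ be a countable $n$-dimensional complex whose orthoscheme metric is injective. Then $X$ has a unique convex geodesic bicombing. It is consistent, reversible and invariant under isometries.
\end{lem}

\begin{proof}
The injective hull of a finite subset of $X$ embeds isometrically in $X$, which has Hausdorff dimension at most $n$. So $X$ has combinatorial dimension at most $n$. By Dress's theorem \cite[Theorem~4.1]{DL15}, this is a closed condition on the distances between $2n+2$ points, so it also holds in an ultrapower $X^\omega$. In a space of finite combinatorial dimension there is at most one convex bicombing, and it is consistent and reversible \cite[Theorem~1.2]{DL15}. It remains to prove existence.

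The space $X$ is complete and has a conical bicombing \cite[Proposition~3.8]{Lan13}. By \cite[Proposition~3.1]{DL15}, there are conical bicombings $\sigma^k$ and integers $n_k \to \infty$ such that the distance between any two geodesics of $\sigma^k$ is convex on $\frac1{n_k}\Z \cap [0,1]$. The ultralimit of any subsequence of $(\sigma^k)$ is a convex bicombing on $X^\omega$, so it does not depend on the subsequence. Hence each sequence $(\sigma^k_{xy}(t))_k$ is Cauchy, and the limits form a convex bicombing on $X$.
\end{proof}

\subsection{The Deligne complex of an arrangement}

Let $\cA$ be a locally finite set of affine hyperplanes of $\R^n$. Let $M=M(\cA) \subset \C^n$ be the complement of their complexifications, and let $\tilde M$ be its universal cover. For $x \in \R^n$, let $\cA_x$ be the set of hyperplanes containing $x$, and let $O_x$ be the open chamber of $\cA \smallsetminus \cA_x$ containing $x$. Set
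$$M_x=M \cap (O_x+i\R^n).$$
This set only depends on the open face of $\cA$ containing $x$. If $y \in O_x$, then $M_y \subset M_x$.

\begin{defi}[Deligne complex]
The \emph{Deligne complex} $\Delta(\cA)$ is the set of pairs $(x,C)$, where $x \in \R^n$ and $C$ is a component of the preimage of $M_x$ in $\tilde M$. Its open cells are the sets $F \times \{C\}$, where $F$ is an open face of $\cA$. The cell $F' \times \{C'\}$ lies in the closure of $F \times \{C\}$ when $F' \subset \overline F$ and $C \subset C'$.
\end{defi}

The projection $\rho:\Delta(\cA) \to \R^n$ identifies each closed cell with a closed face of $\cA$. The \emph{piecewise $\ell^\infty$ metric} is the length metric obtained by pulling back the $\ell^\infty$ norm. The Deligne complex of a product of arrangements is the $\ell^\infty$ product of their Deligne complexes. The following facts are standard (compare~\cite{CD95,Fal95,GH25}).

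\begin{lem} \label{lem:basic} \
\begin{enumerate}
\item The inclusion $M_x \to M(\cA_x)$ is a homotopy equivalence, so $\pi_1(M_x)$ is a retract of $\pi_1(M)$. Each component of $\rho^{-1}(O_x)$ is isomorphic to the part of $\Delta(\cA_x)$ lying over $O_x$.
\item If every $M(\cA_x)$ is aspherical, then $\Delta(\cA)$ is homotopy equivalent to $\tilde M$.
\item Let $\cA' \subset \cA$, and let $N$ be the normal subgroup of $\pi_1(M)$ generated by the meridians of the hyperplanes of $\cA \smallsetminus \cA'$. Then $N \backslash \Delta(\cA)$ is the subdivision of $\Delta(\cA')$ along $\cA$.
\end{enumerate}
\end{lem}

\begin{proof}
1. The space $M(\cA_x)$ is invariant under homotheties centred at $x$, and $M_x$ is its intersection with a convex open neighbourhood of $x$. This gives the homotopy equivalence, which factors through $M$. So each component $C$ over $M_x$ is a universal cover of $M_x$, and the last assertion follows.

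2. Let $P$ be the poset of cells, with the topology whose basic open sets are the stars. There is a continuous map $\Delta(\cA) \to P$, sending a point to its open cell. There is also a continuous map $\tilde M \to P$, sending a point over $x+iy$ to the cell of $(x,C)$, where $C$ contains the point. The preimages of the basic open sets are, respectively, the open stars and the components $C$. They are contractible, so both maps are weak equivalences by~\cite[Theorem~6]{McC66}.

3. The fibre of $\rho$ over $x$ is $\pi_1(M)/\pi_1(M_x)$. By general position, $\pi_1(M(\cA'))=\pi_1(M)/N$, and $\pi_1(M(\cA_x))$ maps onto $\pi_1(M(\cA'_x))$. So the natural map $N \backslash \Delta(\cA) \to \Delta(\cA')$ is bijective on each fibre.
\end{proof}

Suppose that $\cA$ is the arrangement of a finite or Euclidean reflection group $W$, with closed chamber $K$ and Artin group $A=\pi_1(W \backslash M)$. For $x \in K$, let $A_x$ be the standard parabolic subgroup corresponding to the walls of $K$ through $x$. By~\cite{vdL83,CD95}, we have
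\begin{equation} \label{eq:basic}
\Delta(\cA)=(A \times K)/\sim, \qquad (g,x) \sim (h,x) \iff g^{-1}h \in A_x .
\end{equation}
The map $\rho$ sends $[g,x]$ to $\bar g x$, where $\bar g$ is the image of $g$ in $W$. If $W$ is irreducible and Euclidean, this is the Deligne complex of $A$. If $W$ is finite and essential, it is the cone over the \emph{Artin complex} of $A$. We will also use van der Lek's theorem~\cite{vdL83} that standard parabolic subgroups satisfy $A_T \cap A_{T'}=A_{T \cap T'}$.

\section{The semilattice of regions} \label{sec:regions}

\subsection{Geodesic cut-curves}

Let $D$ be a closed disc with $m \geq 1$ marked interior points $z_1,\dots,z_m$. Two points $p^-$ (on the left) and $p^+$ (on the right) divide $\partial D$ into a bottom arc $b_0$ and a top arc $b_m$. A \emph{cut-curve} is an embedded arc $c$ from $p^-$ to $p^+$ which avoids the marked points. We denote by $R_c$ the closed part of $D$ between $b_0$ and $c$; it lies on the right of $c$. The marked points in $R_c$ are \emph{below} $c$, and their number is the \emph{degree} of $c$.

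Let $\cK_m$ be the set of isotopy classes of cut-curves. Write $c \leq c'$ if there are representatives with $R_c \subset R_{c'}$. The braid group $\Br_m=\langle \sigma_1,\dots,\sigma_{m-1} \rangle$ acts on $\cK_m$, as the mapping class group of $D$.

\begin{thm}[{Bessis~\cite{Bes06}, Crisp--McCammond; see \cite[Section~5]{Hae24}}] \label{thm:cut}
The poset $\cK_m$ is a lattice, graded by the degree. The group $\Br_m$ acts simply transitively on its maximal chains. There is a maximal chain $b_0<b_1<\dots<b_m$ such that the stabilizer of $b_k$ is $\langle \sigma_j \mid j \neq k \rangle$.
\end{thm}

Fix a subset $J \subset \{1,\dots,m\}$. We put on $D$ a hyperbolic structure in which $z_j$ is a cone point of angle $\pi$ if $j \in J$, and a cusp otherwise. For each $j$, take an isosceles hyperbolic triangle with base of length $\ell$, whose apex has angle $\pi/2$ if $j \in J$ and is ideal otherwise. Double it along its two equal sides, to obtain a bigon containing $z_j$. Now stack these $m$ bigons. The arcs $b_0$ and $b_m$ are geodesic and, if $\ell$ is large, the angles at $p^\pm$ are less than $\pi$.

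Let $q:E \to D$ be the universal orbifold cover, whose image omits the cusps. It is complete with locally convex boundary, so we may view $E$ as a closed convex subset of $\HH^2$. Its deck group is
$$G=\langle a_1,\dots,a_m \mid a_j^2=1 \text{ for } j \in J \rangle,$$
where $a_j$ is a loop around $z_j$, based on $b_0$. We call the lifts of $p^\pm$ the \emph{corners}; they are extreme points of $E$. We call the lifts of $b_0$ the \emph{floors}. The floors are pairwise disjoint, each corner lies on one of them, and $G$ permutes them simply transitively.

The next lemma is the usual bigon argument (see \cite[Section~1.2]{FM12}). We give the proof because of the cone points.

\begin{lem} \label{lem:straight}
Every cut-curve is isotopic to a unique geodesic cut-curve. If $c \leq c'$ are geodesic, then $R_c \subset R_{c'}$.
\end{lem}

\begin{proof}
Let $c$ be a cut-curve, which we may assume meets $\partial D$ only at $p^\pm$. Its lifts are disjoint arcs joining corners, and $G$ permutes them freely. Replace each lift by the geodesic segment with the same endpoints. The endpoints of two lifts are distinct and unlinked, so these segments are again disjoint and freely permuted. In particular they contain no cone point, and they project to an embedded geodesic cut-curve $\gamma$. Isotopies do not move the endpoints of lifts, so $\gamma$ is the only possible geodesic representative of $c$.

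Isotope $c$ so that it is transverse to $\gamma$ with as few crossings as possible. A \emph{bigon} is a disc of $E$ bounded by an arc in a lift of $c$ and an arc in a lift of $\gamma$. Bigons exist, since corresponding lifts have the same endpoints. Let $B$ be an innermost one. Its interior is a component of $E \smallsetminus q^{-1}(c \cup \gamma)$. An element of $G$ preserving $B$ preserves a lift of $c$, so it is trivial. The two vertices of $B$ lie on one lift of $c$, so they have distinct images. Therefore $q(B)$ is an embedded bigon with no marked point. By minimality its vertices are $p^-$ and $p^+$, so $c$ is isotopic to $\gamma$.

Finally, if $c<c'$, the endpoints of a lift of $c$ and of a lift of $c'$ are never linked. So the geodesic representatives do not cross, and the one with smaller degree lies below the other.
\end{proof}

From now on, cut-curves are represented by geodesics unless stated otherwise. Apart from $b_0$ and $b_m$, they meet $\partial D$ only at $p^\pm$.

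\begin{lem} \label{lem:meet}
Let $c_1,\dots,c_r$ be cut-curves. The component of $R_{c_1} \cap \dots \cap R_{c_r}$ containing $b_0$ is $R_e$, for a piecewise geodesic cut-curve $e$ isotopic to $c_1 \wedge \dots \wedge c_r$.
\end{lem}

\begin{proof}
We may assume that no $c_i$ equals $b_0$. The planar graph $b_0 \cup c_1 \cup \dots \cup c_r$ is a union of cycles sharing the edge $b_0$, so it is $2$-connected. Its face in $D$ adjacent to $b_0$ is therefore bounded by $b_0$ and an embedded arc $e$. Near a point of $e$, the set $\bigcap R_{c_i}$ is a convex sector, whose interior lies in this face. So $R_e$ is a component of $\bigcap R_{c_i}$. Clearly $e \leq c_i$ for all $i$. If $c \leq c_i$ for all $i$, then $R_c \subset \bigcap R_{c_i}$ by Lemma~\ref{lem:straight}, and hence $R_c \subset R_e$.
\end{proof}

We also need a relative of Janiszewski's separation theorem.

\begin{lem} \label{lem:three}
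Let $c_1,c_2,c_3$ be cut-curves, and let $R_i=R_{c_i}$. If a point $y \in D$ can be joined to $b_0$ in each $R_i \cap R_j$, then it can be joined to $b_0$ in $R_1 \cap R_2 \cap R_3$.
\end{lem}

\begin{proof}
The $R_i$ are contractible subcomplexes of a triangulation of $D$. Let $o \in b_0$, and let $Z=(R_1 \cup R_2) \cap R_3$. The class $[y]-[o] \in H_0(R_1 \cap R_2 \cap R_3)$ vanishes in $R_1 \cap R_3$ and in $R_2 \cap R_3$. By the Mayer--Vietoris sequence, it equals $\partial \eta$ for some $\eta \in H_1(Z)$.

The boundary map $H_1(R_1 \cup R_2) \to H_0(R_1 \cap R_2)$ is injective, and $[y]-[o]$ vanishes in $R_1 \cap R_2$. So $\eta$ vanishes in $R_1 \cup R_2$. Now consider the exact sequence
$$H_2(R_1 \cup R_2 \cup R_3) \to H_1(Z) \to H_1(R_1 \cup R_2) \oplus H_1(R_3).$$
The first group is zero since the union is planar, and $H_1(R_3)=0$. Hence $\eta=0$.
\end{proof}

\begin{cor} \label{cor:marked}
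If a marked point is below each $c_i \wedge c_j$, then it is below $c_1 \wedge c_2 \wedge c_3$. If it is above each $c_i \vee c_j$, then it is above $c_1 \vee c_2 \vee c_3$.
\end{cor}

\begin{proof}
The first statement follows from Lemmas~\ref{lem:meet} and~\ref{lem:three}. For the second, turn the disc upside down.
\end{proof}

\subsection{Regions}

\begin{defi}[Region]
A \emph{region} over a cut-curve $c$ is a connected component of $q^{-1}(R_c)$. We denote by $\cR(m,J)$ the set of all regions, ordered by reverse inclusion.
\end{defi}

A region is closed, connected and locally convex, so it is convex. The only region over $b_m$ is $E$, and the regions over $b_0$ are the floors. Any other region $U$ is bounded by floors and by lifts of its curve, which we call the \emph{roofs} of $U$. A roof is the whole intersection of $E$ with a line of $\HH^2$, since its endpoints are corners.

Every region contains a floor, and it contains each floor that it meets. So a family of regions has an upper bound if and only if it has a common floor.

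Identify the floors with the elements of $G$. The floors of a region over $c$ then form a coset $gG_c$, where $G_c$ is the subgroup represented by loops in $R_c$ avoiding the marked points. This subgroup only depends on the isotopy class of $c$. Thus regions correspond to pairs $(c,gG_c)$, and by Lemma~\ref{lem:straight}
\begin{equation} \label{eq:order}
(c,gG_c) \subset (c',g'G_{c'}) \iff c \leq c' \text{ and } gG_c \subset g'G_{c'} .
\end{equation}
In particular, the regions containing a given region over $c$ correspond bijectively to the curves $c' \geq c$. So $\cR(m,J)$ is graded of rank $m$, with minimum $E$.

\begin{pro} \label{pro:join}
If two regions $U,U'$ have a common floor, there is a largest region contained in $U \cap U'$.
\end{pro}

\begin{proof}
Let $c,c'$ be their curves, and let $V$ be the region over $c \wedge c'$ containing the given floor. By~\eqref{eq:order} we have $V \subset U \cap U'$.

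Let $e$ be the curve given by Lemma~\ref{lem:meet} for $c$ and $c'$. The set $U \cap U'$ is convex, hence connected, so it lies in one component of $q^{-1}(R_e)$. This component has the same floors as $V$, because $e$ is isotopic to $c \wedge c'$. So every floor of $U \cap U'$ lies in $V$. If $V' \subset U \cap U'$ is a region, its curve is at most $c \wedge c'$ and its floors lie in $V$. Hence $V' \subset V$.
\end{proof}

\subsection{The Helly property for regions}

The conformal structure of $D$ extends over the marked points. Choose a nowhere vanishing smooth vector field $\xi$ on the resulting disc. Near a cone point, $q$ has the form $w \mapsto w^2$. So $\xi$ lifts to a vector field on $E$ whose only singularities are the cone points, each of index $-1$.

Consider a piecewise geodesic path in $D$ or in $E$, which avoids the marked points and does not backtrack. Its \emph{rotation} is the total change in the angle from $\xi$ to its velocity, where the jump at each break is taken in $(-\pi,\pi)$. For a closed path we include the jump at the base point. The Poincar\'e--Hopf formula gives the following, for positively oriented boundaries.
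\begin{itemize}
\item[(R1)] The boundary of an embedded polygon in $D$ has rotation $2\pi$.
\item[(R2)] The boundary of a compact embedded polygon in $E$, with $N$ cone points in its interior, has rotation $2\pi(1+N)$.
\end{itemize}

For each cut-curve $c$, let $\theta_c:c \to \R$ be a continuous determination of the angle from $\xi$ to the velocity of $c$. We fix $\theta_{b_0}$ arbitrarily, and we normalize the others by
$$\theta_c(p^-)=\theta_{b_0}(p^-)+\delta_c,$$
where $\delta_c \in [0,\pi)$ is the angle between $b_0$ and $c$ at $p^-$. This is a grading of curves, as used by Khovanov and Seidel~\cite{KS02}. At a general crossing of two curves, the difference of the gradings can be arbitrarily large. It is small, however, at crossings which are visible from a floor.

\begin{lem} \label{lem:angle}
Let $U,U'$ be regions over $c,c'$ with a common floor. Let $x$ be an interior point of $E$ lying on a roof of $U$ and on a roof of $U'$, and let $v=q(x)$. Then
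$$|\theta_c(v)-\theta_{c'}(v)|<\pi .$$
\end{lem}

\begin{proof}
Join an interior point of the common floor to $x$ by a geodesic segment. For a generic choice, it avoids the cone points. By convexity, its interior lies in the interior of $U \cap U'$, and it is transverse to the floor and to both roofs. Project it to $D$ and erase its loops. We obtain an embedded piecewise geodesic arc $\alpha$ from a point $o \in b_0$ to $v$, whose interior lies in the interior of $R_c \cap R_{c'}$. It is transverse to $b_0$, $c$ and $c'$ at its endpoints.

Let $\beta$ be the path which follows $b_0$ from $p^-$ to $o$, and then follows $\alpha$. Let $\theta$ be the sum of $\theta_{b_0}(p^-)$ and of the rotation of $\beta$. Close up $\beta$ by following $c$ backwards from $v$ to $p^-$. The result is the positively oriented boundary of an embedded polygon. It turns by some angle $\varepsilon \in (0,\pi)$ at $v$, and by $\pi-\delta_c$ at $p^-$. By (R1),
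$$\big(\theta-\theta_{b_0}(p^-)\big)+\varepsilon+\big(\theta_c(p^-)-\theta_c(v)\big)+(\pi-\delta_c)=2\pi .$$
So $\theta_c(v)=\theta+\varepsilon-\pi$ belongs to $(\theta-\pi,\theta)$. The same path $\beta$ can be used for $c'$, so $\theta_{c'}(v)$ belongs to the same interval.
\end{proof}

\begin{pro} \label{pro:helly}
If three regions pairwise have a common floor, then all three have a common floor.
\end{pro}

\begin{proof}
Let $U_1,U_2,U_3$ be the regions, and $c_1,c_2,c_3$ their curves. The statement is clear if some $U_i$ is a floor or equals $E$, so we exclude these cases. Let $x_{ij}=x_{ji}$ be the midpoint of a floor common to $U_i$ and $U_j$. Let $T \subset E$ be the convex hull of $x_{12},x_{13},x_{23}$. It contains no corner. Below, $i,j,k$ are distinct.

\medskip

We first prove that $U_1 \cap U_2 \cap U_3$ is not empty. Assume the contrary. Then $x_{jk} \notin U_i$, so some roof $\lambda_i$ of $U_i$ separates $x_{jk}$ from $U_i$. Let $H_i$ be the closed half-plane containing $U_i$ whose boundary contains $\lambda_i$. The set $T \cap H_i$ is the convex hull of $x_{ij}$, $x_{ik}$ and two points of $\lambda_i$. Hence
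$$T \cap H_i=T \cap U_i .$$

The segment $\lambda_i \cap T$ has one endpoint on $[x_{ij},x_{jk}]$, and this endpoint lies in $H_j$. Its other endpoint is on $[x_{ik},x_{jk}]$, so it lies in $U_i \cap U_k$, and therefore not in $H_j$. It follows that $\lambda_i$ and $\lambda_j$ meet at a point $v_{ij} \in T$. As $v_{ij} \in U_i \cap U_j$, we have $v_{ij} \notin H_k$.

So $v_{12},v_{13},v_{23}$ span a nondegenerate triangle $\tau$. It has one side on each $\lambda_i$, and it lies on the side of $\lambda_i$ opposite to $U_i$ (see Figure~\ref{fig:triangle}). Orient $\lambda_i$ as a lift of $c_i$. Then $U_i$ is on its right and $\tau$ is on its left. The positive orientation of $\partial \tau$ thus agrees with the orientations of all three roofs.

\begin{figure}[ht]
\begin{center}
\begin{tikzpicture}[scale=0.9]
\draw[fill=black!10] (-3,0) -- (3,0) -- (0,5.2) -- cycle;
\fill[white] (-1.2,1.04) -- (1.2,1.04) -- (0,3.12) -- cycle;
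\draw[thick,->] (-3,1.04) -- (3,1.04) node[right] {$\lambda_1$};
\draw[thick,->] (0.9,4.68) -- (-2.1,-0.52) node[below] {$\lambda_2$};
\draw[thick,->] (2.1,-0.52) -- (-0.9,4.68) node[left] {$\lambda_3$};
\node[left] at (-3,0) {$x_{12}$};
\node[right] at (3,0) {$x_{13}$};
\node[above] at (0,5.2) {$x_{23}$};
\node at (0,1.75) {$\tau$};
\node at (0,0.5) {$U_1$};
\node at (-1.05,2.35) {$U_2$};
\node at (1.05,2.35) {$U_3$};
\end{tikzpicture}
\end{center}
\caption{The triangle $\tau$ inside $T$, in the Klein model.}
\label{fig:triangle}
\end{figure}

Suppose that $\partial \tau$ passes from $\lambda_i$ to $\lambda_j$ at $v_{ij}$. The turning angle there lies in $(0,\pi)$, and it is congruent modulo $2\pi$ to
$$\theta_{c_j}(q(v_{ij}))-\theta_{c_i}(q(v_{ij})).$$
By Lemma~\ref{lem:angle}, it is equal to this difference. The rotation along the side lying on $\lambda_i$ is the increment of $\theta_{c_i} \circ q$. These six contributions add up to zero, which contradicts (R2).

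\medskip

Now choose $y \in U_1 \cap U_2 \cap U_3$. Cone points do not lie on roofs, so we may assume that $y$ is not one. The segment $[y,x_{ij}]$ projects to a path from $q(y)$ to $b_0$ in $R_{c_i} \cap R_{c_j}$. By Lemma~\ref{lem:three}, there is a path from $q(y)$ to $b_0$ in $R_{c_1} \cap R_{c_2} \cap R_{c_3}$. The marked points of this set are interior to it, so we may choose the path to avoid them. Its lift starting at $y$ stays in each $U_i$ and ends on a floor. This floor is common to the three regions.
\end{proof}

Propositions~\ref{pro:join} and~\ref{pro:helly} give the main result of this section.

\begin{thm} \label{thm:regions}
For every $m \geq 1$ and every $J \subset \{1,\dots,m\}$, the poset $\cR(m,J)$ is a flag semilattice.
\end{thm}

\section{The Deligne complexes of subarrangements of type $B_m$} \label{sec:central}

Consider the following arrangements in $\R^m$, where $m \geq 1$ and $J \subset \{1,\dots,m\}$:
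\begin{align*}
\cA_m&=\{x_i=x_j \mid i<j\},\\
\cA_m^0&=\{x_i=x_j \mid i<j\} \cup \{x_i=0 \mid 1 \leq i \leq m\},\\
\cD_m^J&=\{x_i=\pm x_j \mid i<j\} \cup \{x_i=0 \mid i \notin J\}.
\end{align*}
The arrangement $\cB_m=\cD_m^\emptyset$ is the reflection arrangement of type $B_m$. For $J=\{1,\dots,m\}$ we get the one of type $D_m$.

\begin{lem} \label{lem:list}
Let $\cA \subset \cB_n$ have orthogonal double intersections. Up to a signed permutation of the coordinates, $\cA$ is a product of arrangements $\cA_m$, $\cA_m^0$ and $\cD_m^J$.
\end{lem}

\begin{proof}
Suppose that $x_i=\varepsilon x_j$ and $x_j=\varepsilon' x_k$ belong to $\cA$, with $i,j,k$ distinct. They are not orthogonal, and the only other hyperplane of $\cB_n$ containing their intersection is $x_i=\varepsilon\varepsilon' x_k$. So this hyperplane belongs to $\cA$.

Join $i$ to $j$ if $\cA$ contains one of the hyperplanes $x_i=\pm x_j$. Then $\cA$ is a product over the components of this graph, so we may assume that the graph is connected. By the rule above it is complete, and after changing signs $\cA$ contains all the $x_i=x_j$. If $\cA$ contains one hyperplane $x_i=-x_j$, the same rule shows that it contains them all, and $\cA=\cD_n^J$ for some $J$. Suppose that it contains none. If $x_i=0$ belongs to $\cA$, the hypothesis applied to $x_i=0$ and $x_i=x_j$ shows that $x_j=0$ belongs to $\cA$. So $\cA$ is $\cA_n$ or $\cA_n^0$.
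\end{proof}

For $\cA \subset \cB_m$, let
$$Q(\cA)=\rho^{-1}([-1,1]^m) \subset \Delta(\cA),$$
with its length metric. The hyperplanes of $\cB_m$ cut the cube into orthoschemes, whose vertices are ordered by their number of nonzero coordinates. We lift this subdivision to $Q(\cA)$.

\begin{pro} \label{pro:typeD}
The complex $Q(\cD_m^J)$ is isomorphic to $|\cR(m,J)|$, as a complex with ordered simplices.
\end{pro}

\begin{proof}
Assume first that $J=\emptyset$, so that $G$ is the free group $F$ on $a_1,\dots,a_m$. Choose this basis in the standard way, with $F_{b_k}=\langle a_1,\dots,a_k \rangle$. The Artin group of type $B_m$ is
$$A=F \rtimes \Br_m,$$
where $\sigma_k$ sends $a_k$ to $a_{k+1}$, sends $a_{k+1}$ to $a_{k+1}^{-1}a_ka_{k+1}$, and fixes the other $a_j$ (see~\cite{CP05}). Its standard generators are $\sigma_0=a_1$ and $\sigma_1,\dots,\sigma_{m-1}$. They correspond to the walls $x_1=0$ and $x_k=x_{k+1}$ of the chamber $0 \leq x_1 \leq \dots \leq x_m$.

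This chamber meets the cube in an orthoscheme with vertices $v_0,\dots,v_m$, where $v_k$ has $k$ zeros followed by $m-k$ ones. We have
$$A_{v_k}=\langle \sigma_j \mid j \neq k \rangle=F_{b_k} \rtimes \operatorname{Stab}_{\Br_m}(b_k).$$

The group $A$ acts on $\cR(m,\emptyset)$ by
$$g\beta \cdot (c,hF_c)=(\beta c,\,g\beta(h)F_{\beta c}), \qquad g \in F,\ \beta \in \Br_m,$$
and this action preserves the order by~\eqref{eq:order}. A maximal chain of regions amounts to a floor together with a maximal chain of $\cK_m$. So $A$ acts simply transitively on maximal chains, by Theorem~\ref{thm:cut}. The stabilizer of $(b_k,F_{b_k})$ is $A_{v_k}$. The stabilizer of a chain of such regions is the intersection of the corresponding groups $A_{v_k}$. By van der Lek's theorem this is $A_x$, for $x$ in the interior of the face spanned by these $v_k$. Comparing with~\eqref{eq:basic}, we obtain an $A$-equivariant isomorphism $Q(\cB_m) \simeq |\cR(m,\emptyset)|$.

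\medskip

Now let $J$ be arbitrary, and let $N$ be the kernel of $F \to G$. It is generated by the elements $ga_j^2g^{-1}$, with $g \in F$ and $j \in J$. The element $ga_jg^{-1}$ is conjugate to $\sigma_0$ in $A$, and its image in the Coxeter group is the reflection in $x_j=0$. So its square is a meridian of this hyperplane. Moreover, pure braids preserve the conjugacy class of each $a_j$ in $F$, so $N$ is normal in the pure Artin group $\pi_1(M(\cB_m))$. Hence $N$ is the normal subgroup generated by the meridians of $\cB_m \smallsetminus \cD_m^J$. By Lemma~\ref{lem:basic},
$$Q(\cD_m^J)=N \backslash |\cR(m,\emptyset)|.$$
A chain in $\cR(m,\emptyset)$ is given by a chain of curves and a coset in $F/F_c$, where $c$ is the smallest of the curves. The group $N$ only acts on the coset, and $N \backslash F/F_c=G/G_c$. So the $N$-orbits of chains are exactly the chains of $\cR(m,J)$, compatibly with passing to subchains.
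\end{proof}

The Artin complex of type $D_n$ is the link of the origin in the corresponding complex $Q$. Cutting it along the hyperplanes $x_i=0$ amounts to subdividing each edge joining the two types of the fork of the diagram. This is the ordered complex considered in~\cite{GH25}, and with the opposite order in~\cite{Hua24b}.

\begin{cor} \label{cor:Dn}
For every $n \geq 3$, the poset of vertices of the subdivided Artin complex of type $D_n$, with a minimum added, is a flag semilattice.
\end{cor}

\begin{proof}
By Proposition~\ref{pro:typeD}, this poset is $\cR(n,\{1,\dots,n\})$. Apply Theorem~\ref{thm:regions}.
\end{proof}

The two other families are essentially known: see~\cite{Hae24} for $\cA_m$, and~\cite{GH25} for the skewed arrangement $\cA_m^0$. Here is a short proof for both.

\begin{pro} \label{pro:typeA}
The complexes $Q(\cA_m)$ and $Q(\cA_m^0)$ are geometric realizations of flag semilattices.
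\end{pro}

\begin{proof}
By~\eqref{eq:basic} and Theorem~\ref{thm:cut}, a point of $\Delta(\cA_m)$ is a chain $b_0=e_0<\dots<e_r=b_m$ in $\cK_m$, together with real numbers $t_1<\dots<t_r$. Its projection has $x_j=t_i$ when $z_j$ lies between $e_{i-1}$ and $e_i$. Equivalently, it is a nondecreasing right-continuous step function $e:\R \to \cK_m$, going from $b_0$ to $b_m$ and jumping at the $t_i$.

Let $\cI_m$ be the set of intervals $[c,c']$ of $\cK_m$, with $c \leq c'$, ordered by reverse inclusion. To a point of $Q(\cA_m)$ we associate the nested intervals $[e(-s),e(s)]$, for $0<s<1$. We weight each of them by the measure of the corresponding set of parameters $s$. This is a bijection $Q(\cA_m) \to |\cI_m|$, which is affine on each orthoscheme. The vertex $[c,c']$ lies over the vector whose $j$th coordinate is $-1$ if $z_j$ is below $c$, is $1$ if $z_j$ is above $c'$, and is $0$ otherwise.

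The poset $\cI_m$ is graded, with minimum $[b_0,b_m]$. If finitely many intervals $[c_i,c'_i]$ pairwise intersect, then $c_i \leq c'_j$ for all $i,j$. So they have a join, namely $[\bigvee c_i,\bigwedge c'_i]$. Hence $\cI_m$ is a flag semilattice.

\medskip

The arrangement $\cA_{m+1}$ is invariant under diagonal translations, and its slice by $x_{m+1}=0$ is $\cA_m^0$. So $Q(\cA_m^0)=|\cI^0|$, where $\cI^0 \subset \cI_{m+1}$ consists of the intervals $[c,c']$ such that $z_{m+1}$ is above $c$ and below $c'$. This set is closed under enlarging intervals. So it is graded, and two of its elements with an upper bound in $\cI^0$ have their join in $\cI^0$. If three elements have their pairwise joins in $\cI^0$, then their join is in $\cI^0$ by Corollary~\ref{cor:marked}.
\end{proof}

\begin{cor} \label{cor:local}
If $\cA \subset \cB_n$ has orthogonal double intersections, then $Q(\cA)$ is injective and $M(\cA)$ is aspherical.
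\end{cor}

\begin{proof}
Both properties pass to products, so by Lemma~\ref{lem:list} it is enough to consider the three families. Injectivity follows from Theorem~\ref{thm:haettel}(1), Theorem~\ref{thm:regions} and Propositions~\ref{pro:typeD} and~\ref{pro:typeA}.

Up to a trivial factor, $\cA_m$ and $\cA_m^0$ are linearly equivalent to reflection arrangements of type $A$. For $m \geq 2$, every chamber of $\cD_m^J$ is a chamber of type $B_m$ or $D_m$. So all these arrangements are simplicial, and asphericity is Deligne's theorem~\cite{Del72}. The case $m=1$ is obvious.
\end{proof}

\section{Application to affine arrangements} \label{sec:affine}

The arrangement $\cC_n$ defines a triangulation $\Sigma$ of $\R^n$ by orthoschemes, with vertex set $\Z^n$. The vertices of a simplex are ordered by their \emph{type}, which is their number of odd coordinates. For any $\cA \subset \cC_n$, we lift $\Sigma$ to a subdivision of $\Delta(\cA)$. The piecewise $\ell^\infty$ metric is then the orthoscheme metric. The thickening of $\Delta(\cA)$ will always refer to this subdivision.

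\begin{lem} \label{lem:simplicial}
The subdivided $\Delta(\cA)$ is a simplicial complex, and every maximal simplex contains a maximal edge.
\end{lem}

\begin{proof}
Write $\Pi=\pi_1(M)$ and $\Pi_x=\pi_1(M_x)$. Let $x$ be an interior point of a simplex of $\Sigma$, and take base points in $M_x$. The lifts of the simplex correspond to the cosets of $\Pi_x$. To see that a lift is determined by its vertices, we must show that $\Pi_x$ is the intersection of the groups $\Pi_v$, over the vertices $v$. By induction, it suffices to show that $\Pi_y \cap \Pi_v \subset \Pi_x$, where $v$ is a vertex and $y$ is an interior point of the opposite face.

We have $\cA_x=\cA_y \cap \cA_v$. The set $M'=M(\cA_v) \cap (O_y+i\R^n)$ contains $M_y$. Both $M_x$ and $M'$ are intersections of $M(\cA_x)$ with convex open neighbourhoods of $x$, so $M_x \to M'$ is a homotopy equivalence. Hence the retraction $\Pi \to \pi_1(M(\cA_v))=\Pi_v$ sends $\Pi_y$ into $\Pi_x$, as required.

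\medskip

A maximal simplex has a vertex $a$ of type $0$ and a vertex $b$ of type $n$. Let $c$ be a common neighbour of $a$ and $b$, lying over $v$. The arrangement $\cA_v$ is the product of an arrangement in the odd coordinates of $v$ and of an arrangement in its even coordinates. The edge from $c$ to $a$ lies in the first factor, and the edge from $c$ to $b$ lies in the second one. So they span a triangle $a<c<b$.
\end{proof}

\begin{thm} \label{thm:arrangements}
Let $\cA \subset \cC_n$. The piecewise $\ell^\infty$ metric on $\Delta(\cA)$ is injective if and only if $\cA$ has orthogonal double intersections. In that case:
\begin{itemize}
\item the thickening of $\Delta(\cA)$ is a Helly graph;
\item $\Delta(\cA)$ has a unique convex geodesic bicombing, which is consistent and reversible;
\item $M(\cA)$ is aspherical.
\end{itemize}
\end{thm}

\begin{proof}
Assume that $\cA$ has orthogonal double intersections. Each $\cA_x$ is a translate of a subarrangement of $\cB_n$ with the same property, so Corollary~\ref{cor:local} applies to it. By Lemma~\ref{lem:basic}(2), $\Delta(\cA)$ is homotopy equivalent to $\tilde M$. In particular, it is simply connected.

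Since $\Sigma$ is periodic, there is $\varepsilon>0$ such that each ball of radius $3\varepsilon$ in $\R^n$ lies in the open star of some vertex $v$. This star is contained in $O_v$ and in $v+(-1,1)^n$. Distances between points of a ball of radius $\varepsilon$ can be computed inside the concentric ball of radius $3\varepsilon$. By Lemma~\ref{lem:basic}(1), each closed ball of radius $\varepsilon$ in $\Delta(\cA)$ is therefore isometric to a closed ball in one of the injective spaces $Q(\cA_v-v)$. By Theorem~\ref{thm:haettel}(2), $\Delta(\cA)$ is injective.

The first two conclusions follow from Lemma~\ref{lem:simplicial}, Theorem~\ref{thm:haettel}(3) and Lemma~\ref{lem:bicombing}. Injective spaces are contractible, so $\tilde M$ is contractible.

\medskip

Conversely, assume that $H,H' \in \cA$ intersect, are not orthogonal, and are the only hyperplanes containing $H \cap H'$. Near a point over a generic point of $H \cap H'$, the complex $\Delta(\cA)$ is isometric to the cone $Y=\Delta(\{H,H'\})$. After rescaling, it is enough to find finitely many pairwise intersecting balls of $Y$ with no common point.

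We have $M(\{H,H'\}) \simeq (\C^*)^2 \times \C^{n-2}$. So a point of $Y$ consists of a point $x \in \R^n$, of an \emph{$H$-label} if $x \notin H$, and of an \emph{$H'$-label} if $x \notin H'$. Each label is a branch of the argument in one factor $\C^*$. The two labels can be chosen independently, and the $H$-label is constant along paths which do not pass over $H$.

Let $u,u'$ be two distinct points over some $x \in H' \smallsetminus H$, with $d_\infty(x,H)=1$. The balls $B(u,1)$ and $B(u',1)$ intersect, and their intersection lies over $H$. Indeed, if $y$ is not over $H$, its $H$-label differs from that of $u$ or of $u'$. Its distance to this point is then at least $1+d_\infty(\rho(y),H)$. The same holds with $H$ and $H'$ exchanged.

Up to translations and signed permutations, there are two cases. We omit the other coordinates, which we take equal to $0$.
\begin{itemize}
\item $H=\{x_1=x_2\}$ and $H'=\{x_2=x_3\}$. Let $x=(3,1,1)$ and $x'=(1,1,-1)$.
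\item $H=\{x_1=x_2\}$ and $H'=\{x_1=0\}$. Let $x=(0,2)$ and $x'=(1,1)$.
\end{itemize}
In both cases $x \in H'$ is at distance $1$ from $H$, and $x' \in H$ is at distance $1$ from $H'$. Take the unit balls around two points over $x$ and around two points over $x'$. Any point over $x$ and any point over $x'$ lie in a common closed cell, and $d_\infty(x,x') \leq 2$. So the four balls pairwise intersect. A common point would lie over a point of $H \cap H'$ at distance at most $1$ from both $x$ and $x'$. There is no such point.
\end{proof}

\section{Application to Artin groups of Euclidean type} \label{sec:artin}

A reflection arrangement has orthogonal double intersections: if $H$ and $H'$ meet and are not orthogonal, the mirror image of $H'$ in $H$ is a third hyperplane containing $H \cap H'$. Besides $\cC_n$ itself, the following reflection arrangements are contained in $\cC_n$:
\begin{align*}
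\tilde{D_n}&:\ \{x_i \pm x_j=2k\},\\
\tilde{B_n}&:\ \{x_i \pm x_j=2k\} \cup \{x_i=2k\},\\
\tilde{A_{n-1}}&:\ \{x_i-x_j=2k\}.
\end{align*}
The last one is the product of the essential arrangement of type $\tilde{A_{n-1}}$ with a line. In each case the Coxeter group preserves $\Sigma$, the types and the $\ell^\infty$ metric. By~\eqref{eq:basic}, the Artin group acts on $\Delta(\cA)$ by isometries, and on its thickening by automorphisms.

\begin{thm} \label{thm:artin}
Let $\Delta$ be the Deligne complex of the Artin group of type $\tilde{B_n}$ or $\tilde{D_n}$, with $n \geq 3$. The piecewise $\ell^\infty$ metric on $\Delta$ is injective, and the thickening of $\Delta$ is a Helly graph. Moreover $\Delta$ has a unique convex geodesic bicombing, which is consistent, reversible and invariant under the Artin group.
\end{thm}

\begin{proof}
Apply Theorem~\ref{thm:arrangements} to the first two arrangements. The bicombing is invariant because it is unique.
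\end{proof}

Applied to $\cC_n$ and to the third arrangement, Theorem~\ref{thm:arrangements} recovers Haettel's theorems that $\Delta$ is injective in type $\tilde{C_n}$, and that $\Delta \times \R$ is injective in type $\tilde{A_{n-1}}$.

\begin{cor}
Let $A$ be an irreducible Artin group of Euclidean type other than $\tilde{F_4}$, $\tilde{E_6}$, $\tilde{E_7}$ and $\tilde{E_8}$. Its Deligne complex has an $A$-invariant metric with a convex, consistent, reversible geodesic bicombing.
\end{cor}

\begin{proof}
Types $\tilde{B_n}$ and $\tilde{D_n}$ are given by Theorem~\ref{thm:artin}, and types $\tilde{A_n}$ and $\tilde{C_n}$ by \cite[Theorem~8.1]{Hae24}. In type $\tilde{G_2}$ the complex is $2$-dimensional, so the Moussong metric is CAT(0) by~\cite{CD95}.
\end{proof}

We finish by determining when an injective metric exists. The usual topology of $\Delta$ is the one given by its piecewise Euclidean length metric. We use the following theorem of Hoda~\cite{Hod23}: if a virtually abelian group of rank $r$ acts properly and cocompactly by isometries on an injective metric space, then its point group is conjugate in $\operatorname{GL}(r,\R)$ to a group of signed permutations.

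\begin{thm} \label{thm:classification}
Let $A$ be an irreducible Artin group of Euclidean type, with Deligne complex $\Delta$. Consider metrics inducing the usual topology.
\begin{itemize}
\item There is an $A$-invariant injective metric on $\Delta$ if and only if the type is $\tilde{A_1}$, $\tilde{A_3}$, $\tilde{B_n}$, $\tilde{C_n}$ or $\tilde{D_n}$.
\item There is an $(A \times \Z^k)$-invariant injective metric on $\Delta \times \R^k$, for some $k \geq 0$, if and only if the type is $\tilde{A_n}$, $\tilde{B_n}$, $\tilde{C_n}$ or $\tilde{D_n}$.
\end{itemize}
\end{thm}

\begin{proof}
The metrics have been constructed above, since $\tilde{A_1}=\tilde{C_1}$ and $\tilde{A_3}=\tilde{D_3}$.

Conversely, let $d$ be an invariant injective metric on $X=\Delta \times \R^k$. Let $W$ be the Coxeter group, acting on $\R^n$ with chamber $K$. We still write $\rho$ for the projection $X \to \R^{n+k}$. We call \emph{prisms} the translates of $K \times \R^k$, both in $X$ and in $\R^{n+k}$.

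For $w \in W$, let $\hat w \in A$ be the positive lift of a reduced word for $w$. If $w^{-1}w'$ lies in a standard parabolic subgroup of $W$, then $\hat w^{-1}\hat w'$ lies in the corresponding subgroup of $A$. So $\rho$ has a continuous section $s$, given by $s(wx,t)=([\hat w,x],t)$ for $x \in K$.

Use $W$ to transport the restriction of $d$ to $K \times \R^k$ to all the prisms of $\R^{n+k}$. Let $d'$ be the largest pseudometric on $\R^{n+k}$ which is bounded by these metrics on the prisms. It is continuous and $(W \times \Z^k)$-invariant, and $s$ is $1$-Lipschitz from $d'$ to $d$.

We claim that $\rho$ is $1$-Lipschitz from $d$ to $d'$. Let $\gamma:[0,\ell] \to X$ be a unit speed geodesic, and consider the continuous function $f(t)=d'(\rho\gamma(0),\rho\gamma(t))$. Partition $[0,\ell]$ into countably many Borel sets, each of which is mapped by $\gamma$ into one prism. On each of them $f$ is $1$-Lipschitz. So $f([0,\ell])$ has Lebesgue measure at most $\ell$. Since it contains $[0,f(\ell)]$, the claim follows.

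Thus $(\R^{n+k},d')$ is isometric to a $1$-Lipschitz retract of $X$. It is injective, it has the usual topology, and $W \times \Z^k$ acts on it properly and cocompactly. The point group is the finite Weyl group $W_0$, acting on $\R^n \oplus \R^k$ as a reflection group. By Hoda's theorem, $W_0$ is conjugate to a subgroup of the Weyl group of type $B_{n+k}$, generated by reflections.

The irreducible reflection subgroups of this group have type $A$, $B$ or $D$. This excludes $\tilde{G_2}$, $\tilde{F_4}$, $\tilde{E_6}$, $\tilde{E_7}$ and $\tilde{E_8}$. If $k=0$, then $W_0$ also fixes no nonzero vector, so it has type $B_n$ or $D_n$. The type $A_n$ is one of these only for $n=1$ and $n=3$.
\end{proof}

\end{document}
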